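\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ml}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}

\title{Low-lying zeros of Dirichlet $L$-functions\\ without the Riemann Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We show unconditionally that, for every $\beta>1/4$, a positive proportion of primitive Dirichlet $L$-functions have a zero on the critical line within $\beta$ times the average spacing of the central point. For the characters to a single large prime modulus we prove the same for every $\beta>3/10$.
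\end{abstract}

\section{Introduction}

Let $\chi$ be a primitive Dirichlet character of conductor $q>1$. The associated $L$-function is given for $\Re(s)>1$ by
\[
L(s,\chi)=\sum_{n=1}^\infty\frac{\chi(n)}{n^s}=\prod_p\Big(1-\frac{\chi(p)}{p^s}\Big)^{-1},
\]
and it extends to an entire function. Near the central point $s=1/2$, the ordinates of its zeros have average spacing $2\pi/\log q$. We measure the height of the lowest critical zero on this scale, and put
\[
\lambda_\chi:=\min\Big\{\frac{|\gamma|\log q}{2\pi}:\ \gamma\in\mathbb R,\ L(\tfrac12+i\gamma,\chi)=0\Big\}.
\]
The conjectures of Katz and Sarnak \cite{KS} predict that, for every $\beta>0$, a positive proportion of characters have $\lambda_\chi<\beta$.

Assuming the Generalized Riemann Hypothesis (GRH), Hughes and Rudnick \cite{HR} showed that there are characters of large prime conductor with $\lambda_\chi\le 1/4+o(1)$. They also showed that $\lambda_\chi<\beta$ for a positive proportion of these characters when $\beta\ge0.633$. Zhao \cite{Zhao} extended the second result to all $\beta>1/4$, again under GRH; see also \cite{CCM}. Much less has been known unconditionally. Making an estimate of Selberg \cite{Selberg} explicit, Hiary and Zhao \cite{HZ} obtained results of the same kind with a constant of roughly $1000$ in place of $1/4$, and the zeros they find are not known to lie on the critical line. We prove the following two unconditional theorems.

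\begin{thm}\label{thm:average}
Let $\beta>1/4$. For all large $Q$, there are $\gg_\beta Q^2$ primitive characters $\chi$ with conductor in $[Q,2Q]$ such that $\lambda_\chi<\beta$.
\end{thm}

\begin{thm}\label{thm:prime}
Let $\beta>3/10$. For all large primes $q$, there are $\gg_\beta q$ primitive characters $\chi$ modulo $q$ such that $\lambda_\chi<\beta$.
\end{thm}

\begin{rem}
The zeros that we produce have odd order. Theorem \ref{thm:average} removes GRH from the results of Hughes--Rudnick and Zhao with no loss in the constant $1/4$, at the price of an average over the conductor. For a single prime we reach $3/10$, and so fall short of $1/4$. Under GRH, the one-level density theorem of Drappeau, Pratt and Radziwi\l\l\ \cite{DPR} gives some characters in the averaged family with $\lambda_\chi$ slightly below $1/4$.
\end{rem}

The conditional results rest on the explicit formula. We instead look for a sign change of Hardy's function $Z_\chi$, by showing that $Z_\chi(t)Z_\chi(-t)$ has negative mean against a non-negative weight. The use of such products to detect zeros of the Riemann zeta-function goes back to Atkinson \cite{Atkinson}, and Baluyot \cite{Baluyot} combined it with a mollifier. As in the method of Hall \cite{Hall} for large gaps, only mean values on the critical line are needed. Our mollifier is adapted to the two shifts. In this respect it resembles the M\"obius resonator with which Bondarenko and Heap \cite{BH} recently found half-sized gaps between zeros of $\zeta(s)$, assuming the Riemann Hypothesis.

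Two further ingredients are needed. To pass from existence to a positive proportion, we show that the mollified second moment cannot concentrate on a small set of characters. For Theorem \ref{thm:prime} we also use a two-piece mollifier of the type introduced by Michel and VanderKam \cite{MV}. The estimate of Khan, Mili\'cevi\'c and Ngo \cite{KMN} allows the product of the lengths of the two pieces to be $q^{5/8-\ve}$. Lemma \ref{lem:bilinear} below allows $q^{2/3-\ve}$.

\section{An upper bound on $\lambda_\chi$}

Let $Q$ be large and let $\ml=\log Q$. We work with even primitive characters, and we treat two families together.
\begin{itemize}
\item[(I)] The even primitive characters of conductor $q\in[Q,2Q]$, weighted by $W(q/Q)$. Here $W\ge0$ is a fixed smooth function supported in $[1,2]$, not identically zero. In this case we fix $0<\vt<1$.
\item[(II)] The even primitive characters modulo a prime $q=Q$, with equal weights. In this case we fix $0<\vt<1/3$.
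\end{itemize}
The total weight is $\asymp Q^2$ in case (I) and $\asymp Q$ in case (II). We write $\av{\cdot}$ for the average over the family, normalized so that $\av{1}=1$. Let
\[
\Lambda(s,\chi)=\Big(\frac q\pi\Big)^{s/2}\frac{\Gamma(\frac14+\frac s2)}{\Gamma(\frac14)}L(\tfrac12+s,\chi).
\]
The functional equation is $\Lambda(s,\chi)=\epsilon_\chi\Lambda(-s,\overline\chi)$, where $\epsilon_\chi=\tau(\chi)/\sqrt q$ is the normalized Gauss sum. Thus, for either choice of the square root,
\[
Z_\chi(t):=\epsilon_\chi^{-1/2}\Lambda(it,\chi)
\]
is real for real $t$, and
\begin{equation}\label{eq:ZZ}
Z_\chi(t)Z_\chi(-t)=\Lambda(it,\chi)\Lambda(it,\overline\chi)=\overline{\epsilon_\chi}\,\Lambda(it,\chi)\Lambda(-it,\chi).
\end{equation}
If this number is negative, then $L(\frac12+i\gamma,\chi)$ has a zero of odd order with $|\gamma|<t$.

Throughout, $t=\xi/\ml$ with $0<\xi<\pi$ fixed. Our mollifier is
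\[
A(\chi)=\sum_{n\ge1}\frac{\mu(n)\chi(n)}{\sqrt n}P\Big(\frac{\log n}{\ml}\Big),
\]
where $P$ is a fixed smooth real function on $[0,\infty)$ which vanishes for $x\ge\vt$. Implied constants may depend on $\vt$, $\xi$ and the fixed smooth functions.

\subsection{Mean-value estimates}

The next three propositions are proved in Sections \ref{sec:square}, \ref{sec:cross} and \ref{sec:spread}, respectively.

\begin{prop}\label{prop:square}
In both cases we have
\[
\av{Z_\chi(t)Z_\chi(-t)|A(\chi)|^2}=c(\xi,P)+o(1),
\]
where
\[
c(\xi,P)=\frac{\sin\xi}{\xi}\int_0^\vt\big(P'(x)^2-\xi^2P(x)^2\big)dx+P(0)^2\cos\xi.
\]
\end{prop}

\begin{prop}\label{prop:cross}
In case {\rm(II)} we have
\[
\av{Z_\chi(t)Z_\chi(-t)\,\epsilon_\chi A(\chi)^2}=P(0)^2+o(1).
\]
\end{prop}

\begin{prop}\label{prop:spread}
In both cases, for every $\ve>0$ there is a $\rho>0$ with the following property. If $Q$ is large and $E$ is a set of characters with $\av{\mathbf 1_E}\le\rho$, then
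\[
\av{\mathbf 1_E(\chi)\,|L(\tfrac12\pm it,\chi)A(\chi)|^2}\le\ve.
\]
\end{prop}

\subsection{Completion of the proofs of Theorems \ref{thm:average} and \ref{thm:prime}}

Let $P_0(x)=\sin(\xi(\vt-x))$ for $0\le x\le\vt$. Then
\[
\int_0^\vt\big(P_0'(x)^2-\xi^2P_0(x)^2\big)dx=\xi\sin(\xi\vt)\cos(\xi\vt),
\]
and so
\begin{align}
c(\xi,P_0)&=\sin(\xi\vt)\sin\big(\xi(1+\vt)\big),\label{eq:one}\\
c(\xi,P_0)-P_0(0)^2&=2\sin(\xi\vt)\sin\big(\tfrac12\xi\big)\cos\big(\tfrac12\xi(1+2\vt)\big).\label{eq:two}
\end{align}
Since $P_0(\vt)=0$, the function $P_0$ is a limit in $H^1[0,\vt]$ of admissible functions $P$. The left-hand sides of \eqref{eq:one} and \eqref{eq:two} are continuous in this norm.

In case (I), given $\beta>1/4$, choose $\vt<1$ and $\xi$ with
\[
\frac{\pi}{1+\vt}<\xi<\min(\pi,2\pi\beta),
\]
and put $\Omega(\chi)=|A(\chi)|^2$. Then \eqref{eq:one} is negative. In case (II), given $\beta>3/10$, choose $\vt<1/3$ and $\xi$ with
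\[
\frac{\pi}{1+2\vt}<\xi<\min(\pi,2\pi\beta),
\]
and put
\[
\Omega(\chi)=\tfrac12\big|A(\chi)-\overline{\epsilon_\chi A(\chi)}\big|^2=|A(\chi)|^2-\Re\big(\epsilon_\chi A(\chi)^2\big).
\]
Then \eqref{eq:two} is negative. In either case, Propositions \ref{prop:square} and \ref{prop:cross} give an admissible $P$ and a constant $c_0>0$ such that
\[
\av{Z_\chi(t)Z_\chi(-t)\Omega(\chi)}\le-c_0
\]
for all large $Q$.

Let $E$ be the set of $\chi$ with $Z_\chi(t)Z_\chi(-t)<0$. We have $0\le\Omega\le2|A|^2$ and $|Z_\chi(\pm t)|\le|L(\frac12\pm it,\chi)|$. Hence
\[
c_0\le\av{\mathbf 1_E\,|Z_\chi(t)Z_\chi(-t)|\,\Omega}\le\sum_\pm\av{\mathbf 1_E\,|L(\tfrac12\pm it,\chi)A|^2}.
\]
Proposition \ref{prop:spread} with $\ve=c_0/3$ shows that $\av{\mathbf 1_E}\gg1$. For large $Q$, every $\chi\in E$ satisfies $\lambda_\chi<\xi\log q/(2\pi\ml)<\beta$. This proves both theorems.

\begin{rem}
No other choice of $P$ does better. Let $k(x)=\xi\cot(\xi(\vt-x))$, so that $k'=\xi^2+k^2$. Expanding $\int_0^\vt(P'+kP)^2\ge0$ and integrating by parts gives the Wirtinger-type inequality
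\[
\int_0^\vt\big(P'(x)^2-\xi^2P(x)^2\big)dx\ge\xi\cot(\xi\vt)P(0)^2,
\]
and equality holds for $P_0$. If Proposition \ref{prop:cross} were extended to all $\vt<1/2$, the argument would give $\min_\chi\lambda_\chi\le1/4+o(1)$ for a single prime modulus.
\end{rem}

\section{Proof of Proposition \ref{prop:square}}\label{sec:square}

\subsection{Preliminaries}

We treat smooth weights by Fourier inversion, as in Green and Tao \cite{GT}. Let $f$ be a smooth function on $[0,\infty)$ with bounded support. Extending $e^xf(x)$ to a function in $C_c^\infty(\mathbb R)$, we obtain a Schwartz function $\widetilde f$ such that
\begin{equation}\label{eq:fourier}
f\Big(\frac{\log n}{\ml}\Big)=\int_{-\infty}^\infty\widetilde f(\tau)\,n^{-(1+i\tau)/\ml}\,d\tau\qquad(n\ge1).
\end{equation}
By Mertens' estimates,
\begin{equation}\label{eq:mertens}
\sum_{p\le Q}\frac1p\min\Big(1,\frac{T\log p}{\ml}\Big)\ll\log T\qquad(T\ge2).
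\end{equation}
Since $\sum_{p>Q}p^{-1-1/\ml}\ll1$, it follows that
\begin{equation}\label{eq:compare}
\sum_p\frac{|p^{-u/\ml}-p^{-1/\ml}|}{p}\ll\log(2+|u|)\qquad(\Re(u)\ge1).
\end{equation}

We need the twisted second moment. In case (I) it is due to Conrey, Iwaniec and Soundararajan \cite[Theorem 1]{CIS}. In case (II) it is contained in the result of Bui, Pratt, Robles and Zaharescu \cite[Theorem 1.1]{BPRZ}, which holds for all $\vt<51/101$. We take both shifts equal to $it$, and we write $\zeta_q(s)=\zeta(s)\prod_{p\mid q}(1-p^{-s})$.

\begin{thm}\label{thm:twist}
Let $a_h\ll1$ be real numbers supported on $h\le Q^\vt$. In both cases we have
\[
\Big\langle\Lambda(it,\chi)\Lambda(it,\overline\chi)\Big|\sum_h\frac{a_h\chi(h)}{\sqrt h}\Big|^2\Big\rangle=\av{S_q(it)+S_q(-it)}+o(1),
\]
where
\[
S_q(\alpha)=\Big(\frac q\pi\Big)^{\alpha}\frac{\Gamma(\frac14+\frac\alpha2)^2}{\Gamma(\frac14)^2}\zeta_q(1+2\alpha)\sum_{(hk,q)=1}a_ha_k\frac{(h,k)^{1+2\alpha}}{(hk)^{1+\alpha}}.
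\]
\end{thm}

\subsection{Main terms}

Take $a_h=\mu(h)P(\log h/\ml)$ and $\alpha=a/\ml$, where $a=\pm i\xi$. Write $u=1+i\tau_1$ and $v=1+i\tau_2$. By \eqref{eq:fourier}, the sum over $h$ and $k$ equals
\[
\iint\widetilde P(\tau_1)\widetilde P(\tau_2)\,\Pi_q(u,v)\,d\tau_1d\tau_2,
\]
where
\[
\Pi_q(u,v)=\prod_{p\nmid q}\Big(1-\frac1{p^{1+(a+u)/\ml}}-\frac1{p^{1+(a+v)/\ml}}+\frac1{p^{1+(u+v)/\ml}}\Big).
\]
For fixed $u$ and $v$ we have
\[
\Pi_q(u,v)=\big(1+o(1)\big)\frac{\zeta_q(1+(u+v)/\ml)}{\zeta_q(1+(a+u)/\ml)\,\zeta_q(1+(a+v)/\ml)},
\]
because the quotient of the Euler factors at $p$ is $1+O(p^{-2})$ and tends to $1$ for each $p$. Since $\sum_{p\mid q}(\log p)/p=o(\ml)$, it follows that
\[
\zeta_q(1+2\alpha)\Pi_q(u,v)\longrightarrow\frac{(a+u)(a+v)}{2a(u+v)},
\]
uniformly for $Q\le q\le2Q$.

For all $u$ and $v$, the estimate \eqref{eq:compare} gives
\[
\Pi_q(u,v)\ll(2+|\tau_1|+|\tau_2|)^{O(1)}\zeta_q(1+1/\ml)^{-1}.
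\]
Also $\zeta_q(1+2\alpha)\ll\zeta_q(1+1/\ml)$. We may therefore apply dominated convergence. Using $(q/\pi)^\alpha=e^a+o(1)$ and $(u+v)^{-1}=\int_0^\infty e^{-(u+v)x}dx$, we obtain
\begin{align*}
S_q(\alpha)&=\frac{e^a}{2a}\int_0^\infty\big(aP(x)-P'(x)\big)^2dx+o(1)\\
&=\frac{e^a}{2a}\int_0^\vt\big(P'(x)^2-\xi^2P(x)^2\big)dx+\frac{e^a}{2}P(0)^2+o(1).
\end{align*}
The sum of these main terms over $a=\pm i\xi$ is $c(\xi,P)$. In view of \eqref{eq:ZZ}, this proves Proposition \ref{prop:square}.

\section{Proof of Proposition \ref{prop:cross}}\label{sec:cross}

In this section $q$ is a large prime, $e_q(x)=e^{2\pi ix/q}$, and $\overline x$ is the inverse of $x\in\mathbb F_q^\times$. For $x\in\mathbb F_q$ let
\[
\Kl(x)=\frac1{\sqrt q}\sum_{u\ne0}e_q(xu+\overline u).
\]
This sum is real, and $|\Kl(x)|\le2$ by Weil's bound.

\subsection{Lemmas}

\begin{lem}\label{lem:deligne}
Let $a,b,k,k'\in\mathbb F_q^\times$ and $c\in\mathbb F_q$. Then
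\[
\sum_{z\ne0}e_q(k\overline z+cz)\Kl(az^2)\ll\sqrt q
\]
and
\[
\sum_{z\ne0}\Kl\big((k-cz)(k'-cz)\overline z\big)\Kl(az)\Kl(bz)\ll\sqrt q.
\]
\end{lem}

\begin{proof}
Up to sign, $\Kl$ is the trace function of a sheaf of rank $2$ on $\mathbb G_m$ which is lisse, pure of weight $0$, tame at $0$, and totally wild at $\infty$ with Swan conductor $1$; see \cite[Theorem 4.1.1]{Katz}. After omitting at most two values of $z$, each summand is therefore, up to sign, the trace function of a tensor product of lisse sheaves of weight $0$, with bounded rank and bounded Swan conductors.

In both sums the argument of the first factor has a simple pole at $z=0$. So the first factor is totally wild at $0$, while the other factors are tame there. The tensor product is thus totally wild at $0$, and its $H^2_c$ vanishes. The dimension of $H^1_c$ is bounded by the Grothendieck--Ogg--Shafarevich formula, and Deligne's theorem \cite{Deligne} gives the result.
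\end{proof}

For $j\in\mathbb F_q$ and $x,y\in\mathbb F_q^\times$, define
\begin{equation}\label{eq:G}
G_j(x,y)=1+\sum_{n\in\mathbb F_q}e_q(jn)\Kl(nx)\Kl(ny)=1+\sum_{\substack{u,v\ne0\\u+v=-j}}e_q(x\overline u+y\overline v).
\end{equation}
Then $G_0(x,y)=q\mathbf 1_{x=y}$. For $j\ne0$, substitute $u=-j/(1+s)$ and $v=-js/(1+s)$ with $s\ne0,-1$. The constant $1$ supplies the missing term $s=-1$, and we get
\begin{equation}\label{eq:G2}
G_j(x,y)=\sqrt q\,e_q\big(-\overline j(x+y)\big)\Kl\big(\overline j^{\,2}xy\big).
\end{equation}

\begin{lem}\label{lem:complete}
For $j_1,j_2,k_1,k_2\in\mathbb F_q$, let
\[
\mathcal T=\sum_{x,y\ne0}e_q(k_1\overline x+k_2\overline y)G_{j_1}(x,y)G_{j_2}(x,y).
\]
If $j_1j_2k_1k_2=0$ and $j_1+j_2=k_1+k_2=0$, then $\mathcal T\ll q^3$. In all other cases $\mathcal T\ll q^2$.
\end{lem}

\begin{proof}
Suppose first that $j_1j_2k_1k_2\ne0$. Put $c=\overline{j_1}+\overline{j_2}$ and $z=xy$. By \eqref{eq:G2},
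\[
\mathcal T=q\sum_{z\ne0}\Kl\big(\overline{j_1}^{\,2}z\big)\Kl\big(\overline{j_2}^{\,2}z\big)\sum_{x\ne0}e_q\big((k_2\overline z-c)x+(k_1-cz)\overline x\big).
\]
The inner sum equals $\sqrt q\Kl((k_1-cz)(k_2-cz)\overline z)$ unless both of its coefficients vanish. That happens for at most one $z$, which contributes $O(q^2)$. Hence $\mathcal T\ll q^2$ by Lemma \ref{lem:deligne}.

Now suppose that $j_1j_2k_1k_2=0$, and let
\[
\mathcal D(j,k)=\sum_{y\ne0}e_q(k\overline y)G_j(y,y).
\]
We claim that
\begin{equation}\label{eq:reduce}
\mathcal T=q\,\mathcal D(j_1+j_2,k_1+k_2)+O(q^2).
\end{equation}
This is immediate if $j_1j_2=0$. Otherwise we may assume by symmetry that $k_1=0$. Define $G_j(0,y)$ by the last expression in \eqref{eq:G}; it is $O(1)$. Expand $G_{j_1}G_{j_2}$ using that expression, with variables $u_1,v_1,u_2,v_2$, and sum over all $x\in\mathbb F_q$. The terms with a single exponential vanish, and in the terms with two we must have $u_1+u_2=0$. Therefore
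\[
\sum_{x\ne0}G_{j_1}(x,y)G_{j_2}(x,y)=q\,G_{j_1+j_2}(y,y)+O(q),
\]
which gives \eqref{eq:reduce}.

Finally, $\mathcal D(0,0)=q(q-1)$. For $j,k\ne0$, direct calculation from \eqref{eq:G} gives $\mathcal D(0,k)=-q$ and $\mathcal D(j,0)=1$, while $\mathcal D(j,k)\ll q$ by \eqref{eq:G2} and Lemma \ref{lem:deligne}.
\end{proof}

The next lemma combines a bound for the fourth moment of the singular values of a matrix with an amplification by small primes. Trace methods for matrices of Kloosterman sums appear in the work of Pascadi \cite{Pascadi}, and the amplification is in the spirit of Duke, Friedlander and Iwaniec \cite{DFI}.

\begin{lem}\label{lem:bilinear}
Fix $0<\kappa<2/3$. For all complex sequences $(a_n)$ and $(b_m)$, and either sign,
\[
\sum_{m,n\le q^{2/3-\kappa}}a_nb_m\Kl(\pm n\overline m)\ll_\kappa q^{1/2-\kappa/5}\|a\|_2\|b\|_2.
\]
\end{lem}

\begin{proof}
Let $N=\lfloor q^{2/3}\rfloor$, and let $\mathbf K$ be the matrix $(\Kl(\pm n\overline m))_{n,m\le N}$. We first show that
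\begin{equation}\label{eq:schatten}
\tr\big((\mathbf K^{\mathsf T}\mathbf K)^2\big)\ll q^2.
\end{equation}
Put $J=\lfloor q/(4N)\rfloor\asymp q^{1/3}$ and
\[
\phi(n)=4\Big|\frac1J\sum_{j=1}^Je_q(jn)\Big|^2=\sum_{|j|<J}\phi_je_q(jn).
\]
Then $\phi\ge0$ everywhere, $\phi(n)\ge1$ for $|n|\le N$, and $\phi_j\ll1/J$. Let
\[
R(m,m')=\sum_j\phi_jG_j(\overline m,\overline{m'})=\phi(0)+\sum_{n\in\mathbb F_q}\phi(n)\Kl(n\overline m)\Kl(n\overline{m'}).
\]
As quadratic forms, $0\le\mathbf K^{\mathsf T}\mathbf K\le(R(m,m'))_{m,m'\le N}$. Hence
\[
\tr\big((\mathbf K^{\mathsf T}\mathbf K)^2\big)\le\sum_{m,m'\in\mathbb F_q^\times}\phi(m)\phi(m')R(m,m')^2=\sum_{j_1,j_2,k_1,k_2}\phi_{j_1}\phi_{j_2}\phi_{k_1}\phi_{k_2}\mathcal T.
\]
Only $O(J)$ of these quadruples fall into the first case of Lemma \ref{lem:complete}. The sum is therefore $\ll q^2+q^3/J^3\ll q^2$, which proves \eqref{eq:schatten}.

Let $\mathcal B$ denote the bilinear form in the statement. Let $\ell$ run over the primes in $(q^\kappa/2,q^\kappa]$, and let $\nu\gg q^\kappa/\log q$ be their number. Form the $N\times\nu$ matrix $\mathbf A$ whose column $\ell$ has the entry $a_n$ in row $\ell n$ for $n\le q^{2/3-\kappa}$, and zeros elsewhere. Form $\mathbf B$ from $(b_m)$ in the same way. Each row has $O_\kappa(1)$ nonzero entries, so by the Cauchy--Schwarz inequality the operator norms satisfy $\|\mathbf A\|\ll_\kappa\|a\|_2$ and $\|\mathbf B\|\ll_\kappa\|b\|_2$.

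Since $\ell n\cdot\overline{\ell m}=n\overline m$, every diagonal entry of the $\nu\times\nu$ matrix $\mathbf A^{\mathsf T}\mathbf K\mathbf B$ equals $\mathcal B$. H\"older's inequality for its singular values gives
\[
\nu|\mathcal B|=\big|\tr(\mathbf A^{\mathsf T}\mathbf K\mathbf B)\big|\le\nu^{3/4}\|\mathbf A\|\,\|\mathbf B\|\Big(\tr\big((\mathbf K^{\mathsf T}\mathbf K)^2\big)\Big)^{1/4}.
\]
The lemma now follows from \eqref{eq:schatten}.
\end{proof}

\subsection{Mean value calculations}

Let $\Phi(s,\chi)=\Lambda(s+it,\chi)\Lambda(s-it,\chi)$, so that $\Phi(s,\chi)=\epsilon_\chi^2\Phi(-s,\overline\chi)$. By \eqref{eq:ZZ} we must evaluate $\av{\Phi(0,\chi)A(\chi)^2}$. Write
\[
A(\chi)^2=\sum_{m\le q^{2\vt}}\frac{y_m\chi(m)}{\sqrt m},\qquad y_1=P(0)^2,\quad y_m\ll_\ve q^\ve.
\]
Define $\kappa>0$ by $2\vt+3\kappa=2/3$, and let $H=q^{2\vt+\kappa}$.

We integrate $\Phi(s,\chi)(q/H)^s/s$ over the line $\Re(s)=1$, move the line to $\Re(s)=-1$, and apply the functional equation. This gives
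\begin{equation}\label{eq:afe}
\Phi(0,\chi)=\sum_n\frac{d_t(n)\chi(n)}{\sqrt n}V\Big(\frac{nH}{q^2}\Big)+\epsilon_\chi^2\sum_n\frac{d_t(n)\overline\chi(n)}{\sqrt n}V\Big(\frac nH\Big),
\end{equation}
where $d_t(n)=\sum_{ab=n}(a/b)^{it}$ and
\[
V(x)=\frac1{2\pi i}\int_{\Re(s)=1}\frac{\Gamma(\frac14+\frac{s+it}2)\Gamma(\frac14+\frac{s-it}2)}{\Gamma(\frac14)^2}(\pi x)^{-s}\frac{ds}s.
\]
Moving the contour shows that $V(x)\ll_K(1+x)^{-K}$ for every $K$, and that $V(H/q^2)=1+o(1)$.

Consider the first sum in \eqref{eq:afe}. With negligible error we may restrict it to $n\le q^{2+\kappa/2}/H$, and then $mn\le q^{2-\kappa/2}$. For $q\nmid mn$, orthogonality gives
\[
\av{\chi(mn)}=\frac{q-1}{q-3}\,\mathbf 1_{mn\equiv\pm1\,(\mathrm{mod}\,q)}-\frac2{q-3}.
\]
The term $m=n=1$ contributes $P(0)^2+o(1)$. The remaining terms contribute
\[
\ll_\ve q^\ve\sum_{\substack{1<k\le q^{2-\kappa/2}\\k\equiv\pm1\,(\mathrm{mod}\,q)}}\frac1{\sqrt k}+q^{\ve-1}\sum_{k\le q^{2-\kappa/2}}\frac1{\sqrt k}\ll q^{\ve-\kappa/4}.
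\]

In the second sum we may restrict to $n\le Hq^\kappa=q^{2/3-\kappa}$. Opening the Gauss sums gives
\[
\av{\epsilon_\chi^2\chi(m)\overline\chi(n)}=\frac{q-1}{q-3}\cdot\frac{\Kl(n\overline m)+\Kl(-n\overline m)}{\sqrt q}+O(q^{-2}).
\]
The sequences $d_t(n)V(n/H)/\sqrt n$ and $y_m/\sqrt m$ have $\ell^2$-norm $O_\ve(q^\ve)$. By Lemma \ref{lem:bilinear}, the second sum contributes $O_\ve(q^{\ve-\kappa/5})$. This proves Proposition \ref{prop:cross}.

\section{Proof of Proposition \ref{prop:spread}}\label{sec:spread}

Write $L=L(\frac12\pm it,\chi)$. We separate $L$ from $A$ by H\"older's inequality, after giving each of them a short factor which keeps its moments bounded. A related interpolation is used by Heap, Radziwi\l\l\ and Soundararajan \cite{HRS}.

Let $(r,r')=(3,2)$ in case (I), and $(r,r')=(2,3)$ in case (II). Fix $\eta>0$, sufficiently small in terms of $\vt$. Fix a smooth real function $w$ on $[0,\infty)$ with $w(0)=1$ and $w(x)=0$ for $x\ge\eta$. For $0<\delta<1/10$, let $\cP$ be the set of primes in $(\delta^{-2},Q^\delta]$, and define
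\[
M(\chi)=\sum_{p\mid n\Rightarrow p\in\cP}\frac{\mu(n)r^{\omega(n)}\chi(n)}{\sqrt n}w\Big(\frac{\log n}\ml\Big),\qquad
B(\chi)=\sum_{p\mid n\Rightarrow p\in\cP}\frac{\chi(n)}{\sqrt n}w\Big(\frac{\log n}\ml\Big).
\]
Here $\omega(n)$ is the number of prime factors of $n$. We shall prove that, when $Q$ is large in terms of $\delta$,
\begin{align}
\av{|L^rM|^2}&\ll_\delta1,\label{eq:a}\\
\av{|AB|^{2r'}}&\ll_\delta1,\label{eq:b}\\
\av{|LA(1-MB^r)|^2}&\ll\delta^2.\label{eq:c}
\end{align}
The implied constant in \eqref{eq:c} is independent of $\delta$.

These bounds imply the proposition. At least one of $|MB^r|$ and $|1-MB^r|$ is at least $1/2$, and so
\[
|LA|\le2|L^rM|^{1/r}|AB|+2|LA(1-MB^r)|.
\]
Since $1/r+1/r'+1/6=1$, H\"older's inequality gives
\[
\av{\mathbf 1_E|LA|^2}\le O_\delta(\rho^{1/6})+O(\delta^2).
\]
It suffices to choose $\delta$ first and then $\rho$.

\subsection{Lemmas}

Fix a smooth function $g:[0,\infty)\to[0,1]$ which equals $1$ on $[0,11/20]$ and vanishes on $[3/5,\infty)$. Put
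\[
D_\tau(\chi)=\sum_n\frac{\chi(n)}{n^{1/2+(1+i\tau)/\ml}}\,g\Big(\frac{\log n}\ml\Big).
\]

\begin{lem}\label{lem:approx}
For fixed $k\ge1$ and $K\ge2$, and every character in the family,
\[
|L|^k\ll_{k,K}\int_{-\infty}^\infty\frac{|D_\tau(\chi)|^k}{(1+|\tau|)^K}\,d\tau+Q^{-2k}.
\]
\end{lem}

\begin{proof}
By H\"older's inequality we may take $k=1$. Let $\psi$ be an even smooth function supported in $[-1/50,1/50]$ with integral $1$, and let $\Psi(s)=\int\psi(x)Q^{xs}dx$. For $y=\pm t$, the functional equation gives $\Lambda(iy,\chi)=I(y,\chi)+\epsilon_\chi I(-y,\overline\chi)$, where
\[
I(y,\chi)=\frac1{2\pi i}\int_{\Re(s)=100}\Lambda(s+iy,\chi)\Psi(s)\frac{ds}s.
\]
On this line $(q/\pi)^{s/2}\Psi(s)\ll Q^{52}$, and the terms of the Dirichlet series with $n>Q^{11/20}$ are $O(Q^{-54})$ in total. Inserting the factor $g(\log n/\ml)$ therefore changes $I(y,\chi)$ by $O(Q^{-2})$.

We then move the line of integration to $s=(1+i\tau)/\ml$. There the gamma factor and $(q/\pi)^{s/2}$ are bounded, and $\Psi(s)\ll_K(1+|\tau|)^{-K}$. The Dirichlet polynomial becomes $D_{\tau+y\ml}(\chi)$. Since $y\ml\ll1$ and $|D_\tau(\overline\chi)|=|D_{-\tau}(\chi)|$, the lemma follows.
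\end{proof}

Let $X$ be the random completely multiplicative function whose values at the primes are independent and uniform on the unit circle. Write $\|\cdot\|_k$ for the $L^k$-norm of a random variable. For $R(\chi)=\sum_{n\le N}c_n\chi(n)$ we have
\begin{equation}\label{eq:transfer}
\av{|R(\chi)|^2}\ll\sum_{n\le N}|c_n|^2=\|R(X)\|_2^2,
\end{equation}
provided that $N\le Q^2$ in case (I) and $N<Q$ in case (II). This is the large sieve in the first case and orthogonality in the second.

With $x_p(\tau)=X(p)p^{-1/2-(1+i\tau)/\ml}$, define
\[
F(\tau)=\prod_{p\le Q}\frac1{1-x_p(\tau)},\qquad F_\cP(\tau)=\prod_{p\in\cP}\frac1{1-x_p(\tau)},\qquad U(\tau)=\prod_{p\in\cP}\big(1-rx_p(\tau)\big).
\]
Let $g_1(x)=e^{-x}g(x)$. By \eqref{eq:fourier},
\begin{equation}\label{eq:reps}
\begin{aligned}
A(X)&=\int\widetilde P(\sigma)F(\sigma)^{-1}d\sigma,&\qquad D_\tau(X)&=\int\widetilde{g_1}(\sigma)F(\sigma+\tau)\,d\sigma,\\
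B(X)&=\int\widetilde w(\sigma)F_\cP(\sigma)\,d\sigma,& M(X)&=\int\widetilde w(\sigma)U(\sigma)\,d\sigma.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:euler}
Let $\tau_0,\dots,\tau_r$ be real, and put $T=2+|\tau_0|+\dots+|\tau_r|$. There is an absolute constant $C$ such that
\begin{itemize}
\item[\rm(i)] $\|F(\tau_1)/F(\tau_0)\|_6\ll T^C$;
\item[\rm(ii)] $\|F_\cP(\tau_1)/F(\tau_0)\|_6\ll_\delta T^C$;
\item[\rm(iii)] $\|U(\tau_0)F(\tau_1)\cdots F(\tau_r)\|_6\ll_\delta T^C$;
\item[\rm(iv)] $\|U(\tau_0)F_\cP(\tau_1)\cdots F_\cP(\tau_r)-1\|_6\ll\delta\,T^C$.
\end{itemize}
\end{lem}

\begin{proof}
Each product has the form $e^Y$ with $Y=\sum_{p\le Q}Y_p$, where $Y_p$ is an absolutely convergent power series in $X(p)$ with no constant term. The $Y_p$ are independent, uniformly bounded and of mean zero. Put $v=\sum_p\|Y_p\|_\infty^2$. Independence gives $\|e^Y\|_{12}\le e^{O(v)}$, and Hoeffding's inequality gives $\|Y\|_{12}\ll\sqrt v$. Since $|e^Y-1|\le|Y|(1+|e^Y|)$, we also have $\|e^Y-1\|_6\ll\sqrt v\,e^{O(v)}$.

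For all $p$ in (i), and for $p\in\cP$ in the other parts, the linear term of $Y_p$ vanishes when the $\tau_i$ are equal. For these primes,
\[
Y_p\ll\frac1{\sqrt p}\min\Big(1,\frac{T\log p}\ml\Big)+\frac1p,
\]
so they contribute $O(\log T)$ to $v$ by \eqref{eq:mertens}. In (ii) and (iii) the remaining primes satisfy $Y_p\ll p^{-1/2}$, and they contribute $O_\delta(1)$. In (iv) only primes in $\cP$ occur, and we have in addition
\[
v\ll\frac{T^2}{\ml^2}\sum_{p\le Q^\delta}\frac{(\log p)^2}p+\sum_{p>\delta^{-2}}\frac1{p^2}\ll\delta^2T^2.
\]
The four bounds follow.
\end{proof}

\subsection{Bounds from the large sieve and orthogonality}

The polynomial $(AB)^{r'}$ has length at most $Q^{r'(\vt+\eta)}$, which is in the range of \eqref{eq:transfer} for small $\eta$. By \eqref{eq:reps}, Minkowski's inequality and Lemma \ref{lem:euler}(ii), we have $\|A(X)B(X)\|_6\ll_\delta1$. This proves \eqref{eq:b}.

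The polynomial $D_\tau A(1-MB^r)$ has length at most $Q^{3/5+\vt+4\eta}$, which is also in the range of \eqref{eq:transfer}. Lemma \ref{lem:euler}(i) gives $\|D_\tau(X)A(X)\|_4\ll(2+|\tau|)^C$. Since $\int\widetilde w=w(0)=1$, Lemma \ref{lem:euler}(iv) gives $\|1-M(X)B(X)^r\|_4\ll\delta$. Hence
\[
\av{|D_\tau A(1-MB^r)|^2}\ll\delta^2(2+|\tau|)^{2C}.
\]
Now \eqref{eq:c} follows from Lemma \ref{lem:approx} and the trivial bound $A(1-MB^r)\ll Q$.

In case (I), the polynomial $D_\tau^3M$ has length at most $Q^{9/5+\eta}\le Q^2$. By \eqref{eq:transfer} and Lemma \ref{lem:euler}(iii),
\[
\av{|D_\tau^3M|^2}\ll_\delta(2+|\tau|)^{2C}.
\]
Lemma \ref{lem:approx} with $k=6$ then gives \eqref{eq:a} in this case.

\subsection{The mollified fourth moment}

It remains to prove \eqref{eq:a} in case (II), where $r=2$. We use the twisted fourth moment of Hough \cite{Hough}, which extends a theorem of Young \cite{Young}, in the following form.

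\begin{thm}\label{thm:fourth}
There is an absolute constant $c>0$ such that the following holds in case {\rm(II)}. Let $h,k\le q^c$ be coprime and squarefree, and let $\alpha_1,\dots,\alpha_4\ll1/\ml$ satisfy $|\Re(\alpha_j)|\le c/\ml$. Then
\[
\av{\chi(h)\overline\chi(k)L(\tfrac12+\alpha_1,\chi)L(\tfrac12+\alpha_2,\chi)L(\tfrac12+\alpha_3,\overline\chi)L(\tfrac12+\alpha_4,\overline\chi)}
\]
is a sum of six main terms and an error $O(q^{-c})$. The first main term is
\[
\frac{f_1(h)f_2(k)}{\sqrt{hk}}\cdot\frac{\zeta(1+\alpha_1+\alpha_3)\zeta(1+\alpha_1+\alpha_4)\zeta(1+\alpha_2+\alpha_3)\zeta(1+\alpha_2+\alpha_4)}{\zeta(2+\alpha_1+\alpha_2+\alpha_3+\alpha_4)},
\]
where $f_1$ and $f_2$ are multiplicative and, for $p<q$,
\[
f_1(p)=p^{-\alpha_3}+p^{-\alpha_4}+O(1/p),\qquad f_2(p)=p^{-\alpha_1}+p^{-\alpha_2}+O(1/p).
\]
The other five are obtained by exchanging one or both of $\alpha_1,\alpha_2$ with as many of $-\alpha_3,-\alpha_4$, and multiplying by a bounded factor independent of $h$ and $k$.
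\end{thm}

Let $\mathcal M(\alpha_1,\dots,\alpha_4)$ be the average in Theorem \ref{thm:fourth} with $|M(\chi)|^2$ in place of $\chi(h)\overline\chi(k)$. This is an entire function. We must bound it at the point $(iy,iy,-iy,-iy)$, where $y=\pm t$. By the maximum principle, it is enough to bound it when each $\alpha_j$ lies on the circle of radius $2^{-j}c/\ml$ about the corresponding coordinate of this point. Since the radii are distinct, the four zeta-functions in the numerator of each main term are then $O(\ml)$.

Expand $|M|^2$, cancel common factors in the twist, and apply Theorem \ref{thm:fourth}. For small $\eta$ the error terms contribute $o(1)$. By \eqref{eq:fourier}, each main term contributes
\[
\ll\ml^4\iint|\widetilde w(\tau_1)\widetilde w(\tau_2)|\prod_{p\in\cP}\Big|1-\frac{2f_1(p)}{p^{1+u/\ml}}-\frac{2f_2(p)}{p^{1+v/\ml}}+\frac4{p^{1+(u+v)/\ml}}\Big|\,d\tau_1d\tau_2.
\]
Here $u=1+i\tau_1$ and $v=1+i\tau_2$, and in all six terms $f_i(p)=2+O(1/p+\log p/\ml)$. By \eqref{eq:mertens}, the product is
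\[
\ll(2+|\tau_1|+|\tau_2|)^{O(1)}\exp\Big(-\sum_{p\in\cP}\frac4p\Big)\ll_\delta(2+|\tau_1|+|\tau_2|)^{O(1)}\ml^{-4}.
\]
Thus $\mathcal M\ll_\delta1$. This proves \eqref{eq:a} and completes the proof of Proposition \ref{prop:spread}.

\end{document}
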